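# Minimum Star Partitions of Simple Polyhedra Are Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a polyhedron in $\mathbb R^3$ can be partitioned into six star-shaped polyhedra. This holds even if the input is homeomorphic to a ball and has a bounded number of vertices, all with rational coordinates. Moreover, no algorithm, whatever its running time, approximates the minimum number of pieces within a factor $\varepsilon n$, where $n$ is the number of vertices and $\varepsilon>0$ is a constant. Abrahamsen, Blikstad, Nusser and Zhang [STOC 2024 & TheoretiCS 2026] solved the problem for simple polygons in polynomial time and asked about higher dimensions. Our result shows that exact algorithms end at dimension two. In contrast, the covering variant, the Art Gallery Problem, is decidable in every dimension. We also construct polyhedra that can be partitioned into six compact star-shaped sets but need arbitrarily many pieces when the pieces must be polyhedra.

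## 1 Introduction

A set $Q$ is *star-shaped* if it has a point $A$, called a *star center*, such that $Q$ contains the segment from $A$ to each of its points. A *star partition* of a polyhedron $P$ is a finite family of compact star-shaped sets, the *pieces*, whose interiors are pairwise disjoint and whose union is $P$. Let $\mathrm{opt}(P)$ be the minimum size of a star partition of $P$ into polyhedra. A polyhedron is *simple* if it is homeomorphic to a ball.

Avis and Toussaint [4] asked in 1981 how to find a minimum star partition of a simple polygon. Abrahamsen, Blikstad, Nusser and Zhang [2] gave a polynomial-time algorithm four decades later. They raised the higher-dimensional problem as an open question and noted that they knew of no theoretical work on it. We show that in three dimensions the problem can be neither solved nor reasonably approximated.

**Theorem 1.1.** *Consider simple polyhedra $P\subset\mathbb R^3$ with rational vertices.*

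1. *For every fixed $k\ge 6$, it is undecidable whether $\mathrm{opt}(P)\le k$, even if $P$ has $O(k)$ vertices.*
2. *There is an $\varepsilon>0$ such that no algorithm approximates $\mathrm{opt}(P)$ within a factor $\varepsilon n$ for all $P$ with a sufficiently large number $n$ of vertices.*

The theorem follows from a reduction that also covers other definitions of a piece.

**Theorem 1.2.** *There are a constant $\kappa$ and an algorithm that, given a Turing machine $\mathcal T$ and an integer $m\ge 7$, constructs a simple polyhedron $P$ with at most $\kappa m$ vertices, all rational, with the following properties. Start $\mathcal T$ on the empty tape.*

- *(a) If $\mathcal T$ accepts, then $P$ has a star partition into six simple polyhedra.*
- *(b) If $\mathcal T$ runs forever, then $P$ has a star partition into six compact sets, but $\mathrm{opt}(P)\ge m$.*
- *(c) If $\mathcal T$ rejects, then every star partition of $P$ has at least $m$ pieces.*

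In Section 5.3 we deduce that the complexity of optimal pieces has no computable bound, and that the problem is undecidable in every dimension above three as well.

**Related work.** In the plane, Keil [9] solved the version without Steiner points, and the problem is NP-hard for polygons with holes [13]. Minimum triangle partitions of simple polygons may need irrational Steiner points [10]. Covering a polygon with star-shaped sets is $\exists\mathbb R$-complete [1], so in the plane, partitioning is the easier problem. In space the order is reversed, since covering remains decidable by Tarski's theorem [18].

In three dimensions, it is NP-complete to decide whether a polyhedron can be triangulated without Steiner points [17], and decomposition into terrains is NP-hard [8]. Chazelle [6] partitions a polyhedron into $O(n^2)$ convex pieces. This is an $O(n^2)$-approximation for our problem, so some polynomial factor is achievable. Well-known undecidable problems in geometry concern tilings of unbounded space [5, 7] and the infinite paths of light rays among mirrors [14]. Our problem concerns a bounded solid and a constant number of pieces.

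Two ideas in our proof come from the theory of timed systems. Alur, Feder and Henzinger [3] studied constraints on Boolean signals that never refer to an exact delay, and showed that they are decidable when the constants are rational. Miller [11] showed that irrational constants allow timed automata to simulate counter machines. Our geometry produces inexact constraints whose constants are logarithms of rational numbers, and we use Miller's idea to exploit their irrationality.

**Challenges.** A piece in $\mathbb R^3$ is a two-parameter family of segments, so it can hold an unbounded amount of information. There are three obstacles to using this information. First, every point of $P$ must belong to a piece, including the points in the shadows that the pieces cast on each other. Second, two pieces interact only within planes through both of their centers. To pass information from one such family of planes to another, we use an opening of positive width, and this blurs the information. Third, the star centers are not prescribed, and extra pieces may have their centers anywhere.

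### 1.1 Practical Motivation

Star partitions of the free space are used in motion planning, where the space often has three or more dimensions [19]. Theorem 1.1 shows that a method with a good guarantee on the number of pieces must restrict the input or relax the problem.

### 1.2 Technical Overview

**Regions and signals.** A projective map sends six intended star centers to infinity, so that each piece becomes a union of parallel rays. We divide space into three regions arranged as a pinwheel. Each region is sliced by planes parallel to a coordinate plane, and each slice can be covered by either of two ray directions. The choice of direction, as a function of the slice, is a Boolean signal.

**Pockets.** Between the regions we leave small *pockets*, from which only some of the directions can escape. A pocket on the axis of the pinwheel forces one of three signals to be true; it resembles a tripod of [2]. A pair of pockets on the interface of two regions forbids two signals from both being true.

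**Scale as time.** Each pocket narrows to a point. Near that point, it relates the signals at all positions whose *ratios* lie in a fixed range. On a logarithmic scale this is one constraint, repeated along an infinite time axis. The constraint is blurred, but the boundary of the range is exact, and this suffices to compare the times at which two signals switch. We store the counters of a counter machine in these switching times. A polyhedral partition has only finitely many switches, so it describes a computation that halts.

**Stacking.** The construction so far is a *chamber*. We stack $m$ chambers and join them by thin, bent connectors, so that no point except the six intended centers sees two chambers. In a partition with fewer than $m$ pieces, some chamber is therefore covered from the intended centers alone.

### 1.3 Open Problems & Discussion

Testing whether $\mathrm{opt}(P)=1$ is a linear program. We do not know the smallest $k$ for which the problem is undecidable. The best computable approximation factor lies between $\Omega(n)$ and $O(n^2)$. Our reduction relies on exact alignments, so it would be interesting to know what can be computed when $P$ may be perturbed slightly. We have not tried to optimize $\kappa$.

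### 1.4 Organization

Section 2 defines the constraint systems that link logic and geometry. Section 3 shows that they simulate Turing machines. Section 4 realizes a constraint system by a chamber, and Section 5 proves the theorems. Appendix A verifies that our polyhedra and pieces are homeomorphic to balls.

## 2 Preliminaries

### 2.1 Definitions

A *polyhedron* is a finite union of non-degenerate tetrahedra. A *convex cell* is an intersection of finitely many closed half-spaces and may be unbounded. A set is *semilinear* if it is a finite Boolean combination of half-spaces. We write $\mathbf 1=(1,1,1)$.

We use two elementary facts about a star partition of $P$. The interiors of the pieces together are dense in $P$, because the boundary of a compact set is nowhere dense. Also, if $p$ is an interior point of a piece with star center $A$, then all points of the segment $pA$ other than $A$ are interior points of that piece.

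### 2.2 Star Centers at Infinity

Let $\mathcal D$ be the set of the six directions
$$a_z=(2,1,0),\quad a_x=(0,2,1),\quad a_y=(1,0,2),$$
$$b_z=(0,1,0),\quad b_x=(0,0,1),\quad b_y=(1,0,0).$$
Whenever we define an object with subscript $z$, the substitution $x\to y\to z\to x$ defines the corresponding objects with subscripts $x$ and $y$. Statements carry over in the same way.

The *$d$-ray* from $p$ is $p+\mathbb R_{\ge0}\,d$. A set is *$d$-closed* if it contains the $d$-ray from each of its points.

On the orthant $\mathcal O=[0,\infty)^3$, define
$$\pi(p)=\frac{p}{1+|p|},\qquad\text{where } |(x,y,z)|=x+y+z .$$
This is a projective bijection onto the standard simplex without its facet $|p|=1$. It maps segments to segments. It maps the $d$-ray from $p$ to the half-open segment from $\pi(p)$ to $A_d=d/|d|$. We call the six points $A_d$ *special*.

For $S\subseteq\mathcal O$, let $\widehat S$ be the closure of $\pi(S)$. If $S$ is a rational convex cell, then $\widehat S$ is a rational convex polytope. If $S$ is $d$-closed, then $\widehat S$ is star-shaped with center $A_d$.

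### 2.3 Constraint Systems

Let $f_0(t)=\min\{2t,(t+1)/2\}$ for $t\in[0,1]$, and let
$$C=\{(x,y,z)\in(0,1)^3 : x<f_0(z),\ y<f_0(x),\ z<f_0(y)\}.$$
A *constraint system* has variables grouped into triples $(X_j,Y_j,Z_j)$, $j=1,\dots,g$. The members of a triple have *types* $x$, $y$ and $z$. A *solution* makes each variable true or false at every $t\in(0,1)$, subject to the following constraints.

- **Triple constraints**, one for each $j$. There is no $(x,y,z)\in C$ such that $X_j$ is false at $x$, $Y_j$ is false at $y$, and $Z_j$ is false at $z$.
- **Conflicts** $(V,V',\lambda,\mu)$, where $V\ne V'$ have the same type and $0<\lambda<\mu$ are rational. There are no $t,t'$ with $\lambda<t'/t<\mu$ such that $V$ is true at $t$ and $V'$ is true at $t'$.
- **Bans** $(V,t_0,t_1)$, where $0\le t_0<t_1\le1$ are rational. The variable $V$ is false on $(t_0,t_1)$.

A solution is *finite* if each variable changes its value finitely often. It is *locally finite* if this holds on every interval $(\delta,1)$ with $\delta>0$.

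## 3 From Machines to Constraint Systems

In this section we prove the following proposition.

**Proposition 3.1.** *From a Turing machine $\mathcal T$ one can compute a constraint system with $O(1)$ variables and constraints such that:*

- *if $\mathcal T$ accepts, the system has a finite solution;*
- *if $\mathcal T$ runs forever, it has a locally finite solution but no finite solution;*
- *if $\mathcal T$ rejects, it has no solution.*

We pass through two intermediate problems. All their constants lie in the additive group $\Gamma=\{\log_2 r: r\in\mathbb Q_{>0}\}$, which contains the integers.

### 3.1 Rules

A *rule* is a finite set of inequalities $u\le v+\gamma$, where $u,v\in\{r_0,\dots,r_6,r'_0,\dots,r'_6\}$ and $\gamma\in\Gamma\cap[-1,1]$. We require every rule to contain the *standard inequalities*
$$r_0\le r_0'\le r_0,\qquad r'_0\le r'_i\le r'_0+1,\qquad r'_i\le r'_i\qquad(0\le i\le 6).$$
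The last of these is trivially true, but it will give us a useful clause.

Suppose we are given rules $1,\dots,E$, one of which is *final*, and a start vector $r^0\in(\Gamma\cap[0,1])^7$ with $r^0_0=0$. A *run* is a sequence $r^0,e_0,r^1,e_1,\dots$ in which $(r,r')=(r^\nu,r^{\nu+1})$ satisfies rule $e_\nu$. The run ends with $r^{\nu+1}$ if $e_\nu$ is final, and must continue otherwise. Every vector in a run lies in $[0,1]^7$ and has $r_0=0$.

**Lemma 3.2.** *There is a fixed list of rules for which one can compute, from $\mathcal T$, a start vector with the following properties. If $\mathcal T$ accepts, there is a finite run. If $\mathcal T$ runs forever, there is an infinite run and no finite run. If $\mathcal T$ rejects, there is no run.*

*Proof.* By Minsky's theorem [12, Chapter 14], there is a fixed two-counter machine that, started with counter values computable from $\mathcal T$, accepts, rejects or runs forever as $\mathcal T$ does. Its instructions increment a counter, or test a counter for zero and decrement it if it is positive.

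Let $\omega=\log_2(3/2)$, which is irrational, and let $\{\cdot\}$ denote the fractional part. Consider a configuration with counters $n_1,n_2$, and an integer $\bar n\ge\max\{n_1,n_2,1\}$. We represent them by any $r\in[0,1]^7$ such that $r_0=0$ and

- $r_i\equiv n_i\omega \pmod 1$ for $i=1,2$;
- $r_3=\{\bar n\omega\}$, and $r_4$ and $r_5$ are the minimum and maximum of $\{\omega\},\{2\omega\},\dots,\{\bar n\omega\}$;
- $r_6\in\Gamma$ is a code for the current state.

Since $0<r_4\le r_5<1$, we have $n_i=0$ if and only if $r_i\in\{0,1\}$, and $n_i>0$ if and only if $r_4\le r_i\le r_5$. Thus both outcomes of a test are expressed by non-strict inequalities. For $u,v\in[0,1]$, we have $u\equiv v+\omega \pmod 1$ if and only if $u=v+\omega$ or $u=v+\omega-1$. This expresses increments and decrements.

In every step we also increment $\bar n$, by requiring $r_3'\equiv r_3+\omega$, $r_4'=\min\{r_4,r_3'\}$ and $r_5'=\max\{r_5,r_3'\}$. Constants are expressed as offsets from $r_0$. One step of the machine is then a positive Boolean combination of admissible inequalities. The terms of its disjunctive normal form, together with the standard inequalities, are the non-final rules. The final rule requires $r_6$ to code the accepting state. No rule applies in the rejecting state.

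A representation of the initial configuration is computable and has entries in $\Gamma$. By induction, every run follows the computation, and the computation can be followed by a run unless it rejects. ∎

### 3.2 Timed Formulas

A *signal* is a function $\mathbb R\to\{\text{true},\text{false}\}$, and a *literal* is a signal or its negation. A *clause* is an expression
$$\ell_1[\gamma_1]\vee \ell_2[\gamma_2]\vee \ell_3[\gamma_3]$$
with literals $\ell_i$ and *offsets* $\gamma_i\in\Gamma$. It *fails at* $(\tau_1,\tau_2,\tau_3)$ if each $\ell_i$ is false at $\tau_i+\gamma_i$. The *spread* of this triple is $\max_i\tau_i-\min_i\tau_i$.

A *prescription* requires a literal to be true on a bounded open interval with endpoints in $\Gamma$. A *timed formula* is a finite set of clauses and mutually consistent prescriptions. A choice of signals that obeys the prescriptions is

- a *strong model* if no clause fails at a triple with spread less than $6$ and $\tau_1-\tau_2<5$;
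- a *weak model* if no clause fails at a triple with spread less than $5$ and all $\tau_i>1$.

The two notions have the same bound on $\tau_1-\tau_2$. This is what allows exact comparisons.

**Lemma 3.3.** *From rules and a start vector one can compute a timed formula, whose number of clauses and prescriptions depends only on the rules, such that:*

1. *A run gives a strong model in which each signal changes finitely often in every bounded interval, and finitely often in total if the run is finite.*
2. *A weak model gives a run. If all signals are eventually constant, this run is finite.*

*Proof.* Put $L=6E+13$, $T=4L$ and $T_\nu=(\nu+1)T$. The signals are $R_0,\dots,R_6$, $G_1,\dots,G_E$, $S_0,\dots,S_{E-1}$ and $S_*$. Near time $T_\nu$, the signal $R_i$ will switch from true to false at $T_\nu+r_i^\nu$, and $G_e$ will indicate that $e_\nu=e$. The signals $S_*$ and $S_e$ force some rule to be chosen.

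Consider an inequality $u\le v+\gamma$ of rule $e$, with $u\in\{r_i,r_i'\}$ and $v\in\{r_j,r_j'\}$. Let $\theta_u=T$ if $u$ is primed and $\theta_u=0$ otherwise, and define $\theta_v$ likewise. We add the clause
$$R_j[\theta_v-5]\ \vee\ \neg R_i[\theta_u+\gamma]\ \vee\ \neg G_e[-3].\tag{1}$$
We also add the clauses
$$\neg G_e[-T]\vee\neg R_0[-1]\vee S_*[0]\qquad(e\text{ non-final}),\tag{2}$$
$$\neg S_*[0]\vee R_0[1]\vee S_0[0],\tag{3}$$
$$\neg S_{e-1}[0]\vee G_e[0]\vee S_e[0]\qquad(1\le e\le E),\tag{4}$$
where $S_E$ stands for $G_E$. We prescribe that $R_i$ is true on $T_0+(-2,r_i^0)$ and false on $T_0+(r^0_i,3)$, and that $S_0$ is true on $T_0+(-1,1)$.

**From a run to a strong model.** Whenever $r^\nu$ is defined, make $R_i$ true on $T_\nu+(-2L,r_i^\nu]$. Whenever $e_\nu$ is defined, make

- $G_{e_\nu}$ true on $T_\nu+[-L,L]$;
- $S_*$ true on $T_\nu+[-L-6,7]$;
- $S_e$ true on $T_\nu+[-13-6e,\,13+6e]$ for $0\le e<e_\nu$.

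All other values are false. The windows $T_\nu+(-2L,2L)$ are disjoint, and the prescriptions hold. Suppose a clause fails at a triple with spread less than $6$ and $\tau_1-\tau_2<5$.

For (1), we have $e=e_\nu$ and $|\tau_3-3-T_\nu|\le L$ for some $\nu$. Put $s_1=\tau_1-5-T_\nu$ and $s_2=\tau_2-T_\nu$. Then $s_1<s_2$, and both $s_1$ and $s_2+\gamma$ lie in $(-2L,2L)$. Since the first two literals are false, the values of $u$ and $v$ in step $\nu$ satisfy $v<s_1$ and $s_2+\gamma\le u$. Hence $u>v+\gamma$, contradicting the rule.

For (2), we have $|\tau_1-T_\nu|\le L$ for some $\nu$ such that $e_\nu$ is defined. As $R_0$ is true at $\tau_2-1$, we get $\tau_2\le T_\nu+1$. Thus $\tau_3\in T_\nu+(-L-6,7)$, where $S_*$ is true.

For (3), we have $\tau_1\in T_\nu+[-L-6,7]$. As $R_0$ is false at $\tau_2+1$, we get $\tau_2>T_\nu-1$. Thus $\tau_3\in T_\nu+(-7,13)$, where $S_0$ is true.

For (4), we have $e\le e_\nu$, and $\tau_2$ and $\tau_3$ are within $13+6e\le L$ of $T_\nu$. So $G_e$ is true at $\tau_2$ if $e=e_\nu$, and $S_e$ is true at $\tau_3$ otherwise. Each case is a contradiction.

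**From a weak model to a run.** Say that $R_i$ has *value* $\rho\in[-2,3]$ at step $\nu$ if it is true on $T_\nu+(-2,\rho)$ and false on $T_\nu+(\rho,3)$. Assume inductively that $S_0$ is true at $T_\nu$ and that each $R_i$ has value $r_i^\nu$ at step $\nu$. This holds for $\nu=0$.

The clauses (4), at $(T_\nu,T_\nu,T_\nu)$, show that some $G_e$ is true at $T_\nu$. Put $e_\nu=e$. For $-2<s_1<s_2<3$, the triple $(T_\nu+s_1+5,\ T_\nu+s_2,\ T_\nu+3)$ has spread less than $5$. So for each inequality of rule $e$, clause (1) gives:

$(*)$ There are no $-2<s_1<s_2<3$ such that $R_j$ is false at $T_\nu+\theta_v+s_1$ and $R_i$ is true at $T_\nu+\theta_u+s_2+\gamma$.

Applied to $r_i'\le r_i'$, this shows that $R_i$ has a value $r_i^{\nu+1}$ at step $\nu+1$.

We claim that an inequality $u\le v+\gamma$ of the rule holds whenever one of the values $u,v$ lies in $[0,1]$. Suppose that $v<u-\gamma$. Choose $s_1<s_2$ just above $v$ if $v\in[0,1]$, and just below $u-\gamma$ otherwise. Then $s_1,s_2\in(-2,3)$, $v<s_1$ and $-2<s_2+\gamma<u$. This contradicts $(*)$.

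The claim gives first $r_0^{\nu+1}=0$, then $r^{\nu+1}\in[0,1]^7$, and then all inequalities of the rule. If $e$ is not final, clauses (2) and (3) at $(T_{\nu+1},T_{\nu+1},T_{\nu+1})$ show that $S_0$ is true at $T_{\nu+1}$. This completes the induction. If the run is infinite, then $R_0$ changes its value at every $T_\nu$. ∎

### 3.3 From Formulas to Constraints

The next lemma adapts the standard reduction from satisfiability to independent set.

**Lemma 3.4.** *From a timed formula one can compute a constraint system, whose number of variables and constraints is bounded in terms of the number of clauses and prescriptions, such that:*

1. *A strong model with finitely many changes gives a finite solution. One with finitely many changes in every bounded interval gives a locally finite solution.*
2. *A solution gives a weak model. If the solution is finite, all signals are eventually constant.*

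*Proof.* Write $t=2^{-\tau}$, so that variables are functions of a time $\tau>0$. A conflict now restricts the difference of two times, and the rational constants correspond to constants in $\Gamma$. The set $C$ becomes a subset of
$$\Delta=\{\tau_1-\tau_2<1,\ \tau_2-\tau_3<1,\ \tau_3-\tau_1<1\}$$
that contains $\Delta\cap(1,\infty)^3$. Triples in $\Delta$ have spread less than $2$.

**Links.** Let $I$ be an open interval of length $8$ with endpoints in $\Gamma$. A *link* $(V,V',I)$ forbids $V$ to be true at $\tau$ and $V'$ to be true at $\tau'$ when $\tau'-\tau\in I$. If $V$ and $V'$ have the same type, this is a conflict.

Otherwise, add a new triple. Let $B$ and $B'$ be its members with the types of $V$ and $V'$, and ban the third member everywhere. On $\Delta$, the time of $B'$ minus the time of $B$ ranges over an interval $J$, which is $(-1,2)$ or $(-2,1)$. Write $I=(3,4)+J+I'$, where $I'$ is an open interval. Add a conflict from $V$ to $B$ for differences in $(3,4)$, and one from $B'$ to $V'$ for differences in $I'$.

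If the link is violated at $\tau,\tau'$, choose $\sigma\in\tau+(3,4)$ and $\sigma'\in\tau'-I'$ with $\sigma'-\sigma\in J$. The conflicts make $B$ false at $\sigma$ and $B'$ false at $\sigma'$. These times extend to a triple in $\Delta$, whose entries exceed $1$ because $\sigma>3$. So the triple constraint is violated. Conversely, if the link holds, make $B$ and $B'$ false exactly where the two conflicts require it. Then the triple constraint holds, and finiteness and local finiteness are preserved. We may therefore use links as constraints.

**The system.** Create a triple for each clause, whose variables of types $x,y,z$ stand for its first, second and third literal. If the variable for $\ell[\gamma]$ is true at $\tau$, we say that it *claims* $\ell$ on $\tau+\gamma+(-2,2)$.

Use links to forbid overlapping claims of a literal and its negation. For offsets $\gamma$ and $\gamma'$, the forbidden interval is $\gamma-\gamma'+(-4,4)$. Use bans to forbid claims that overlap a prescription of the opposite literal.

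Given a strong model, make each variable true exactly when its claim would be correct. The links and bans hold. If a triple constraint were violated, its clause would fail at a triple that differs from a point of $\Delta$ by less than $2$ in each entry. Such a triple has spread less than $6$ and $\tau_1-\tau_2<5$, which is impossible.

Given a solution, make each signal true exactly where it is claimed or prescribed to be true. Then all claims and prescriptions are correct. Consider a clause and a triple $(\tau_i)$ with spread less than $5$ and entries greater than $1$. Contract the triple by a factor $5$ about the midpoint of its range. Each entry moves by less than $2$, and the result lies in $\Delta\cap(1,\infty)^3$. Hence some variable of the clause claims $\ell_i$ at $\tau_i+\gamma_i$, and the clause does not fail.

The statements about finiteness are immediate from both constructions. ∎

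Proposition 3.1 follows by combining Lemmas 3.2, 3.3 and 3.4.

## 4 The Chamber

Fix a constraint system with $g$ triples, and number its conflicts and bans $1,\dots,h$. We construct an unbounded set $D\subset\mathcal O$ whose partitions into $d$-closed sets, $d\in\mathcal D$, correspond to solutions.

### 4.1 Construction

**Constants.** In each conflict $(V,V',\lambda,\mu)$, we may assume that $V$ belongs to an earlier triple than $V'$. Choose rational *slopes* $0<\alpha<\beta\le1$ and $0<\alpha'<\beta'\le 1$ with $\alpha'/\beta=\lambda$ and $\beta'/\alpha=\mu$. To do so, fix $\beta/\alpha$ between $1$ and $\mu/\lambda$, and take $\alpha$ small. For $t,t'>0$ we then have
$$\lambda<t'/t<\mu\iff \exists\zeta:\ \alpha\zeta<t<\beta\zeta\ \text{ and }\ \alpha'\zeta<t'<\beta'\zeta.\tag{5}$$
For a ban, put $\alpha=1/2$ and $\beta=1$. Let $H\ge3$ be an integer greater than all $1/\alpha$ and $1/\alpha'$. Put
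$$z_i=4g+3+i(H+2),\qquad M=z_{h+1},\qquad N=20M.$$

Define $f(t)=4j+f_0(t-4j)$ on $[4j,4j+1]$ for $j=1,\dots,g$, and $f(t)=t$ elsewhere. The function $f$ is continuous, has slopes at least $1/2$, and satisfies $t\le f(t)\le t+1$.

**Regions.** Let $\Lambda_z=\{x\ge f(z),\ z\le f(y)\}$. The sets $\Lambda_x,\Lambda_y,\Lambda_z$ have disjoint interiors, and the complement of their union is $\{x<f(z),\ y<f(x),\ z<f(y)\}$. This complement is the union of the *central pockets* $C_j=C+4j\mathbf 1$.

Next we tilt the interfaces far from the diagonal. Let
$$q=q_z=x+y-2z-M,\qquad W_z=\{x\le f(z),\ q_z\ge0\}.$$
In $W_z$ we have $y>x+1$ and $y>z+1$, so $W_z\subset\Lambda_x$. We transfer $W_z$ from $\Lambda_x$ to $\Lambda_z$, and do the same cyclically. This gives the *regions*
$$\Omega_z=\{z\le f(y)\}\cap\{q_y\le0\}\cap\big(\{x\ge f(z)\}\cup\{q_z\ge0\}\big).$$
The three regions and the central pockets cover $\mathbb R^3$ and have disjoint interiors. The region $\Omega_z$ is $a_z$-closed and $b_z$-closed, since each condition in its definition is preserved in both directions.

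We often use $(x,q,z)$ as coordinates. In these coordinates the six directions are as follows.

| | $a_z$ | $b_z$ | $a_x$ | $b_x$ | $a_y$ | $b_y$ |
|---|---|---|---|---|---|---|
| $x$ | 2 | 0 | 0 | 0 | 1 | 1 |
| $q$ | 3 | 1 | 0 | −2 | −3 | 1 |
| $z$ | 0 | 0 | 1 | 1 | 2 | 0 |

**Ridges, walls and ports.** We place the following objects in $W_z$. The *ridge* is
$$\{0\le x\le f(z),\ \ z\le z_0,\ \ q\ge0,\ \ y\le z+M+2\}.$$

Suppose that conflict or ban number $i$ concerns variables of type $x$, and write $\zeta=z-z_i$. Its *wall* is
$$\{0\le x\le z_0,\ \ 0\le q\le5,\ \ H\le\zeta\le H+1\}.$$
Below the wall we place one or two *ports*. A port belongs to a variable $X_j$ and has parameters $(\alpha,\beta,t_0,t_1)$.

- A conflict has an *$a$-port* for $V$ with parameters $(\alpha,\beta,0,1)$ and a *$b$-port* for $V'$ with parameters $(\alpha',\beta',0,1)$.
- A ban $(V,t_0,t_1)$ has a *closed port* for $V$ with parameters $(\alpha,\beta,t_0,t_1)$.

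For a port of $X_j$, put $\xi=x-4j$ and
$$\varphi(\zeta)=\min\{t_0+\alpha\zeta,\,t_1\},\qquad \psi(\zeta)=\min\{t_0+\beta\zeta,\,t_1\}.$$
The *pocket* of the port is the open tetrahedron
$$K=\{0<\zeta<H,\ \ 0<q<\tfrac32(\xi-\varphi(\zeta)),\ \ \xi<\psi(\zeta)\}.$$
Its projection to the $(\xi,\zeta)$-plane is $\{\alpha\zeta<\xi-t_0<\beta\zeta,\ \xi<t_1\}$. The pocket lies in the *mound*
$$\{0\le\zeta\le H,\ \ 0\le q\le\tfrac32(\xi-\varphi^*),\ \ \xi\le\psi^*\},$$
where $(\varphi^*,\psi^*)$ is $(-1,\psi(\zeta))$ for an $a$-port, $(\varphi(\zeta),2)$ for a $b$-port, and $(-1,2)$ for a closed port. The *hood* of the port is the closure of the part of the mound outside $\overline K$.

In a plane of constant $z$, the pocket is thus a triangle standing on the line $q=0$. The hood covers its slanted side, its vertical side, or both. Distinct mounds are disjoint.

Constraints on variables of types $y$ and $z$ are placed in $W_x$ and $W_y$ in the same way. The ridges, walls and hoods are the *obstacles*. All coordinates of all these objects are at most $4M$.

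**The chamber.** Let $\Theta=\{0\le\min(x,y,z)\le M\}$, and put $u=2y-x$. Along $a_z$, the coordinate $u$ is constant and $x$ increases. Along $b_z$, the coordinate $x$ is constant and $u$ increases. The condition $q_y\le 0$ reads $u\ge z-M$. The set $\Omega_z\cap\Theta$ is the union of the following parts:

- the *core* $\Omega_z\cap\{0\le x\le N,\ u\le N,\ 0\le z\le M\}$;
- the *$a_z$-tube* $\{x\ge N,\ z-M\le u\le N,\ 0\le z\le M\}$;
- the *$b_z$-tube* $\{u\ge N,\ 0\le x\le N,\ 0\le z\le M\}$;
- the two *remainders* $\{x\ge N,\ u\ge N,\ 0\le z\le M\}$ and $\{z\ge M,\ 0\le x\le M,\ q\ge0\}$.

Let $F_z$ be the closure of what is left of the core after removing the ridge, the walls and the mounds. The *chamber* $D$ is the union of $F_x,F_y,F_z$, the six tubes and the closures of all pockets. Equivalently, $D$ is the closure of $\Theta$ with the obstacles and the six remainders removed.

**Lemma 4.1.**

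1. *For $d\in\{a_z,b_z\}$, the $d$-ray from a point of $F_z$ stays in $F_z$ until it enters the $d$-tube, which is $d$-closed.*
2. *The $a_z$-ray from a point of $C_j$ stays in $C_j$ until it reaches $x=f(z)$, at a point of $F_z$.*
3. *Let $K\subset W_z$ be the pocket of a port. The $b_x$-ray from a point of $K$ stays in $K$ until it reaches $q=0$, at a point of $F_x$. In an $a$-port, the $a_z$-ray stays in $K$ until it reaches $F_z$ at $\xi=\psi(\zeta)$. In a $b$-port, the $b_z$-ray stays in $K$ until it reaches $F_z$ at $q=\frac32(\xi-\varphi(\zeta))$.*

*Proof.* (1) In $\Omega_z$, the inequality $x<f(z)$ implies $q\ge0$. So within the core, and up to boundary points, each ridge, wall or mound is defined by a range of $z$ and by upper bounds, depending on $z$, on some of $x$, $y$, $q$ and $q-\frac32x$. Along $a_z$ and $b_z$, the coordinate $z$ is constant and these quantities do not decrease. Hence a ray cannot enter these sets from outside.

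(2) Along $a_z$, neither $f(x)-y$ nor $f(y)-z$ decreases, because $f$ has slopes at least $1/2$. At the exit point we have $q_y<0$ and $q_z<0$, so this point lies in $\Omega_z$ and in no ridge, wall or mound.

(3) Along $b_x$, the coordinate $\xi$ is constant, $\psi$ does not decrease, and $q$ decreases at rate $2$. The upper bound on $q$ decreases at rate at most $\frac32\alpha<2$. So the ray exits through $q=0$. At that point $x<f(z)$ and $y>f(x)$, so the point lies in the core of $\Omega_x$. It is outside $W_x$, so it lies in $F_x$.

The direction $a_z$ preserves $\zeta$ and $q-\frac32\xi$, and $b_z$ preserves $\zeta$ and $\xi$. So these rays exit through the stated faces, and in the stated ports they leave the mound there. ∎

### 4.2 From Partitions to Solutions

**Lemma 4.2.** *Let $U_d$, $d\in\mathcal D$, be pairwise disjoint open sets whose union is dense in every pocket. Suppose that each $U_d$ is $d$-closed, and that no $d$-ray from a pocket point in $U_d$ meets the interior of an obstacle or the set $\{\min(x,y,z)\ge M+1\}$. Then the constraint system has a solution. If the sets $U_d$ are semilinear, it has a finite solution.*

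*Proof.* Define the open set
$$\Pi(X_j)=\{t:\text{ some point of }C_j\cap U_{a_x}\text{ has }x=4j+t\},$$
and define $\Pi(Y_j)$ and $\Pi(Z_j)$ cyclically. Make each variable $V$ true exactly on the closure of $\Pi(V)$. If the sets $U_d$ are semilinear, then $\Pi(V)$ is a finite union of intervals.

**Triple constraints.** A point of $C_j$ has $z-1<x<f(z)$ and $q<0$. Its $b_z$-ray reaches $q=0$ at $y=2z-x+M<z+M+1$ and then enters the interior of the ridge. Thus $C_j$ is disjoint from $U_{b_z}$, and likewise from $U_{b_x}$ and $U_{b_y}$. So on a dense subset of $C$, we have $x\in\Pi(X_j)$, $y\in\Pi(Y_j)$ or $z\in\Pi(Z_j)$. Taking closures gives the triple constraint.

**Ports.** Let $K$ be the pocket of a port of $X_j$, and let $K^*$ be the open set of its points with $\xi\in\Pi(X_j)$. Consider $p\in K^*$. Its $y$-coordinate is $q+2z-x+M>M+1$. We go through the six directions.

- The $a_y$-ray from $p$ keeps $y$ fixed while $x$ and $z$ grow, so it reaches $\min(x,y,z)\ge M+1$. Hence $p\notin U_{a_y}$.
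- The $a_x$-ray keeps $x$ and $q$ fixed and enters the interior of the wall. Hence $p\notin U_{a_x}$.
- There is a point $p_0\in C_j\cap U_{a_x}$ with the same $x$-coordinate as $p$ and a smaller $y$-coordinate. Along its $a_x$-ray, $q$ is constant and negative. When this ray reaches the $y$-coordinate of $p$, it has a larger $z$-coordinate than $p$, because $q(p)>0$. So it meets the $b_x$-ray from $p$. Hence $p\notin U_{b_x}$.
- Unless the port is a $b$-port, the $b_z$-ray crosses the slanted side of $K$ into the interior of the hood. In that case $p\notin U_{b_z}$.
- Unless the port is an $a$-port, the $a_z$-ray and the $b_y$-ray stay strictly below the line $q=\frac32(\xi-\varphi(\zeta))$ and cross $\xi=\psi(\zeta)$ into the interior of the hood. In that case $p\notin U_{a_z}\cup U_{b_y}$.

**Bans.** In a closed port, the open set $K^*$ meets no $U_d$, so it is empty. Every $\xi\in(t_0,t_1)$ occurs in $K$. Thus $\Pi(X_j)$, and hence also its closure, is disjoint from $(t_0,t_1)$.

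**Conflicts.** Suppose that a conflict is violated. Since its inequalities are strict, it is violated by some $t\in\Pi(V)$ and $t'\in\Pi(V')$. By (5), there is a non-empty open interval $I$ of values $\zeta$ such that $(t,\zeta)$ lies in the projection of the pocket $K_1$ of the $a$-port, and $(t',\zeta)$ lies in the projection of the pocket $K_2$ of the $b$-port.

The points of $K_1^*$ with $\zeta\in I$ form a non-empty open set, so this set meets $U_{a_z}\cup U_{b_y}$. The values of $\zeta$ on the intersection include an open interval $I'\subseteq I$. In the same way, some $p_2\in K_2^*$ with $\zeta\in I'$ lies in $U_{b_z}$. Choose $p_1\in K_1\cap(U_{a_z}\cup U_{b_y})$ with the same $\zeta$ as $p_2$.

The $x$-coordinate of $p_2$ exceeds that of $p_1$ by more than $3$. Along the ray from $p_1$, the coordinate $q$ grows at least as fast as $x$. So this ray reaches the $x$-coordinate of $p_2$ with $q>3>q(p_2)$, and there it meets the $b_z$-ray from $p_2$. This contradicts the disjointness of the sets $U_d$. ∎

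### 4.3 From Solutions to Partitions

**Lemma 4.3.** *If the constraint system has a locally finite solution, then $D$ is the union of closed sets $Q_d$, $d\in\mathcal D$, with disjoint interiors, where $Q_d$ is $d$-closed. If the solution is finite, each $Q_d$ is a finite union of convex cells with non-empty interiors.*

*Proof.* Change each variable at isolated points so that $(0,1)$ is divided into non-degenerate intervals on which the variable is alternately true and false. Count each dividing point as both true and false. Every true point is a limit of points that were true before, and likewise for false points. Each constraint forbids an open set of tuples, so all constraints still hold.

We now colour $D$ with the six directions. The $d$-tube gets colour $d$.

**Plates.** The *$a$-levels* of $F_z$ form the closure of the set of the following numbers:

- $4j+t$, where $Z_j$ is true at $t$;
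- $z_i+\zeta$, where $i$ is a conflict $(V,V',\lambda,\mu)$ of type $x$ and $V$ is true at some $\xi$ with $\alpha\zeta<\xi<\beta\zeta$.

The *$b$-levels* form the closure of the rest of $[0,M]$. For each maximal interval of $a$-levels, take the part of $F_z$ with $z$ in the interior of the interval. Its closure is a *plate* of colour $a_z$. The $b$-levels give plates of colour $b_z$ in the same way. By Lemma 4.1(1), the union of a plate of colour $d$ and the $d$-tube is $d$-closed.

**Central pockets.** Translate $C_j$ to $C$, and extend $f_0$ by the identity outside $[0,1]$. For $p=(x,y,z)\in C$, let $x^-$ be the largest number at most $x$ at which $X_j$ is false. Define $y^-$ and $z^-$ likewise. If these numbers do not exist, use the default values $-1$, $-2$ and $-3$, respectively. Consider the three inequalities
$$x^-\ge f_0(z^-),\qquad y^-\ge f_0(x^-),\qquad z^-\ge f_0(y^-).$$
At least one of them holds, since $(x^-,y^-,z^-)\notin C$ by the triple constraint. They cannot all hold, since then $x^-=y^-=z^-$ would be a fixed point of $f_0$, whereas $f_0$ has no fixed point in $(0,1)$ and the default values are distinct. Hence exactly one of the three cyclic versions of the condition
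$$x^-\ge f_0(z^-)\quad\text{and}\quad z^-<f_0(y^-)\tag{6}$$
holds. We give $p$ the colour $a_z$ if (6) holds, and the colours $a_x$ and $a_y$ in the other two cases.

Suppose $p$ has colour $a_z$. Then $Z_j$ is not false at $z$, for otherwise $x\ge x^-\ge f_0(z^-)=f_0(z)$. So the level of $p$ is interior to an interval of $a$-levels. Along the $a_z$-ray, $z^-$ is constant and $x^-$ and $y^-$ do not decrease, so (6) is preserved. By Lemma 4.1(2), the ray keeps the colour $a_z$ until it enters a plate of that colour.

**Port pockets.** The pocket of a closed port gets colour $b_x$. Its variable is false on $(t_0,t_1)$, so by Lemma 4.1(3) the $b_x$-rays enter a plate of colour $b_x$.

Now consider a port of a conflict, with variable $X_j$ and with its slopes written as $\alpha,\beta$. For an $a$-port, let $d=a_z$ and call $\zeta$ *bad* if $z_i+\zeta$ is a $b$-level. For a $b$-port, let $d=b_z$ and call $\zeta$ *bad* if $z_i+\zeta$ is an $a$-level. We claim:

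$(**)$ If $X_j$ is true at $\xi$ and $\alpha\zeta<\xi<\beta\zeta$, then $\zeta$ is not bad.

For an $a$-port, this follows from the definition of the $a$-levels. For a $b$-port, a counterexample would persist under small changes of $\zeta$. We could therefore assume that $z_i+\zeta$ is one of the numbers listed in the definition of the $a$-levels. By (5), the conflict would be violated.

For $p\in K$, let $\xi^-$ be the largest number at most $\xi$ at which $X_j$ is true, and let $\zeta^-$ be the largest bad number in $(0,\zeta]$. The default value for both is $0$. Give $p$ the colour $d$ if $\xi^->\alpha\zeta^-$, and the colour $b_x$ otherwise.

If $p$ has colour $d$, then $\zeta$ is not bad, for otherwise $\alpha\zeta<\xi^-\le\xi<\beta\zeta$, contradicting $(**)$. Along the $d$-ray, $\zeta$ is constant and $\xi$ does not decrease, so the colour is preserved.

If $p$ has colour $b_x$, then $X_j$ is not true at $\xi$, for otherwise $\xi^-=\xi>\alpha\zeta\ge\alpha\zeta^-$. Along the $b_x$-ray, $\xi$ is constant and $\zeta$ increases, so the colour is again preserved. In both cases, Lemma 4.1(3) shows that the ray enters a plate of its own colour.

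**The pieces.** Let $Q_d$ be the closure of the set of points of colour $d$. We have shown that it is $d$-closed.

Fix a pocket and a plate of colour $d$, and consider the points of colour $d$ in the pocket whose rays enter this plate. For these points, the coordinate that is constant along the plate's slices ranges over an open interval. Its rounded value $z^-$, $\zeta^-$ or $\xi^-$, where one is used, is constant there. The colour condition then amounts to lower bounds on the other coordinates. So these points form a convex set. If it is non-empty, its closure is a three-dimensional convex polytope, which we call a *bit*.

Thus $Q_d$ is the closure of the union of a tube, plates and bits. Outside a closed, nowhere dense union of planes, the colour is locally constant, so the sets $Q_d$ have disjoint interiors. If the solution is finite, there are finitely many plates and bits. ∎

## 5 Undecidability

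### 5.1 Stacking Chambers

For a small rational $\eta\in(0,1)$, define the *legs*
$$\Sigma_{b_z}=\{z=0,\ 0\le x\le\eta,\ y\ge x\},\qquad \Sigma_{a_z}=\{z=0,\ 0\le y\le x,\ |2y-x|\le\eta\}.$$
The leg $\Sigma_d$ is $d$-closed and lies within distance $\eta$ of the line $\mathbb Rd$. The six legs are arranged cyclically around the origin in $\partial\mathcal O$. Consecutive legs share a segment starting at the origin, and the other pairs share only the origin. Let $\Sigma$ be their union.

Fix rational points $c_0=0,c_1,\dots,c_{24}=\mathbf 1$, strictly increasing in every coordinate, such that for each $d\in\mathcal D$, no three of them have collinear projections along $d$. A generic choice has this property. Choose $\eta$ so small that the property persists when each projected point is moved by at most $\eta$.

Let $\Xi$ be the polygonal path $c_0c_1\dots c_{24}$. The *connector* is $\Sigma+\Xi$. The surfaces $\partial\mathcal O+c$, $c\in\Xi$, are pairwise disjoint, and the connector meets $\partial\mathcal O+c$ exactly in $\Sigma+c$. Hence the connector is the union of the six sets $\Sigma_d+\Xi$, which have disjoint interiors and are $d$-closed.

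**Lemma 5.1.** *No path of at most two segments in the connector joins $\partial\mathcal O$ to $\partial\mathcal O+\mathbf 1$.*

*Proof.* Such a path contains a point of $\Sigma+c_i$ for each $i=0,\dots,24$. There are two segments and six legs, so three of these $25$ points lie on the same segment and in translates of the same leg $\Sigma_d$. Their projections along $d$ are collinear, and each is within $\eta$ of the projection of its point $c_i$. This contradicts the choice of $\eta$. ∎

Let $v_j=j(M+1)\mathbf 1$, and define
$$P^\circ=\bigcup_{j=0}^{m-1}(D+v_j)\ \cup\ \bigcup_{j=0}^{m-2}(\Sigma+\Xi+M\mathbf 1+v_j),\qquad P=\widehat{P^\circ}.$$
The chambers and connectors occupy consecutive ranges of $\min(x,y,z)$. Every unbounded part of $P^\circ$ is a prism in a direction from $\mathcal D$. Hence $P$ consists of $\pi(P^\circ)$ and the six special points.

The proof of the next lemma is deferred to Appendix A.

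**Lemma 5.2.** *The polyhedron $P$ is simple. Suppose the sets $Q_d$ come from a finite solution as in Lemma 4.3, and let $Q^\circ_d$ be the union of the copies of $Q_d$ and of $\Sigma_d+\Xi$ in $P^\circ$. Then each $\widehat{Q^\circ_d}$ is a simple polyhedron.*

**Lemma 5.3.** *If $P$ has a star partition with fewer than $m$ pieces, then the constraint system has a solution. If the pieces are polyhedra, it has a finite solution.*

*Proof.* Fix a star center in each piece. Suppose a piece with a non-special center contains points of both $\pi(D+v_j)$ and $\pi(D+v_{j'})$, where $j\neq j'$. The segments from the center to these points pull back to a path of two segments in $P^\circ$ that passes through a connector. This contradicts Lemma 5.1.

There are fewer than $m$ pieces, so for some $j$, the set $\pi(D+v_j)$ meets only pieces with special centers. Let $U_d$ be the preimage under $\pi$ of the union of the interiors of the pieces with center $A_d$, translated by $-v_j$.

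By Sections 2.1 and 2.2, the sets $U_d$ are open, pairwise disjoint and $d$-closed, and their union is dense in every pocket. They lie in $P^\circ-v_j$, so they avoid the interiors of the obstacles. A ray in $P^\circ-v_j$ cannot lead from a pocket to $\{\min(x,y,z)\ge M+1\}$. This follows from Lemma 5.1 if $j<m-1$, and for $j=m-1$ there are no such points. If the pieces are polyhedra, the sets $U_d$ are semilinear. Now apply Lemma 4.2. ∎

### 5.2 Proofs of the Theorems

*Proof of Theorem 1.2.* Construct $P$ from the constraint system of Proposition 3.1. It is computable and rational, and it is simple by Lemma 5.2. The system has $O(1)$ variables and constraints, so each chamber and connector is defined by $O(1)$ planes. Apart from the special points, only consecutive chambers and connectors meet. Thus $P$ has $O(m)$ vertices.

If $\mathcal T$ accepts or runs forever, the system has a locally finite solution. Define $Q^\circ_d$ from this solution as in Lemma 5.2. By Lemma 4.3, the six sets $\widehat{Q^\circ_d}$ form a star partition of $P$ with centers $A_d$. If $\mathcal T$ accepts, we use a finite solution, and the pieces are simple polyhedra by Lemma 5.2.

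If $\mathcal T$ runs forever, there is no finite solution, so $\mathrm{opt}(P)\ge m$ by Lemma 5.3. If $\mathcal T$ rejects, there is no solution, so every star partition has at least $m$ pieces by the same lemma. ∎

*Proof of Theorem 1.1.* For part 1, take $m=k+1$. Then $\mathrm{opt}(P)\le k$ if and only if $\mathcal T$ accepts, which is undecidable.

For part 2, take $\varepsilon=1/(7\kappa)$. Suppose an algorithm returns a number between $\mathrm{opt}(P)$ and $\varepsilon n\cdot\mathrm{opt}(P)$ whenever $n\ge n_0$. Fix $m\ge\max\{7,n_0\}$. Each chamber contributes vertices, so $m\le n\le\kappa m$. The algorithm returns at most $6m/7$ if $\mathcal T$ accepts, and at least $m$ otherwise. This would decide whether $\mathcal T$ accepts. ∎

### 5.3 Consequences

**Corollary 5.4.** *For every class of compact sets that contains the simple polyhedra, it is undecidable whether a simple polyhedron has a star partition into at most six members of the class.*

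*Proof.* By Theorem 1.2(a) and (c), a decision procedure would separate the accepting machines from the rejecting ones. These two sets are recursively inseparable [15]. ∎

**Corollary 5.5.** *For each fixed $k\ge6$, the problem of deciding whether $\mathrm{opt}(P)\le k$ is complete for the recursively enumerable sets. No computable function of $P$ bounds the number of tetrahedra needed to describe an optimal partition.*

*Proof.* For fixed $s$, the existence of a star partition into at most $k$ pieces, each a union of at most $s$ tetrahedra, is a first-order sentence over the reals. Such sentences are decidable [18]. Trying $s=1,2,\dots$ shows that the problem is recursively enumerable, and Theorem 1.2 gives hardness. A computable bound on $s$ would make the problem decidable. ∎

**Corollary 5.6.** *For all $\delta\ge3$ and $k\ge6$, it is undecidable whether a rational polyhedron in $\mathbb R^\delta$ can be partitioned into at most $k$ star-shaped polyhedra.*

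*Proof.* Take $P$ from Theorem 1.2 with $m=k+1$. For $S\subseteq P$, let
$$\widetilde S=\{(p,w)\in S\times\mathbb R^{\delta-3}: 0\le w_i\le1-|p|\text{ for all }i\}.$$
If $\mathcal T$ accepts, the six pieces of $P$ lift to a star partition of $\widetilde P$ with centers $(A_d,0)$.

Conversely, suppose $\widetilde P$ has a star partition into fewer than $m$ polyhedra. Segments in $\widetilde P$ project to segments in $P$, and $(A_d,0)$ is the only point above $A_d$. As in Lemma 5.3, the part of $\widetilde P$ above some chamber meets only pieces with centers $(A_d,0)$.

For generic $\theta\in(0,1)^{\delta-3}$, the affine $3$-space $w=(1-|p|)\theta$ lies in no hyperplane spanned by a facet of a piece. This space contains all six points $(A_d,0)$ and meets $\widetilde P$ in an affine copy of $P$. Intersecting it with the interiors of the pieces gives semilinear sets $U_d$ as in Lemma 5.3. So the system has a finite solution, and $\mathcal T$ accepts. ∎

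## A Topology of the Polyhedron and the Pieces

We prove Lemma 5.2. In this appendix we identify a set $S$ with $\widehat S$, so unbounded sets include their points at infinity. We use two standard facts about polyhedral $3$-balls [16, Chapter 3].

- **Gluing.** If two balls intersect in a disk that lies in both boundaries, their union is a ball.
- **Removal.** If $B\subset B'$ are balls and $B\cap\partial B'$ is a disk, then the closure of $B'\setminus B$ is a ball.

**The chamber is a ball.** The set $\Theta$ is a simplex from which we remove a smaller simplex with the same facet at infinity, so it is a ball.

The horizontal cross-sections of the ridge in $W_z$ are convex polygons that vary continuously with $z$ and shrink to a segment at $z=0$. So the ridge is a ball. It meets $\partial\Theta$ in a triangle in the plane $x=0$.

The hood of an $a$-port or a $b$-port also has continuously varying convex cross-sections. The hood of a closed port is a prism from which we remove a tetrahedron that meets the prism's boundary in one face. So all hoods are balls. Each hood meets its wall in its top cross-section. Hence a wall together with its hoods is a ball, and it meets $\partial\Theta$ in a parallelogram in the plane $x=0$.

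The ridges and the walls with their hoods are pairwise disjoint, and they are disjoint from the remainders. Each remainder is convex and meets $\partial\Theta$ in two faces that share a segment at infinity. Distinct remainders share at most a special point, which is an endpoint of such a segment. Removing all these balls one at a time shows that $D$ is a ball.

**Each $Q_d$ is a ball.** Assume the solution is finite, and let $d\in\{a_z,b_z\}$. Use the coordinates $(x,u)$ in horizontal planes.

By Lemma 4.1(1), a cross-section of a plate is closed under increasing $x$ or $u$ up to $N$. Its part with $x\ge N-1$ and its part with $u\ge N-1$ are rectangles. Hence it is star-shaped with respect to every point of the square $[N-1,N]^2$. Cut the plate at the heights of its vertices. Each layer is a continuous family of such polygons and is therefore a ball. Consecutive layers meet in a polygon of the same kind. By gluing, the plate is a ball.

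The plates of colour $d$ are pairwise disjoint, and each meets the convex $d$-tube in a quadrilateral. So their union with the tube is a ball.

The bits of colour $d$ are pairwise disjoint, since they lie in different pockets or belong to different plates. A bit meets the tube and the plates exactly in its part of the exit surface given in Lemma 4.1. Every line in direction $d$ through the bit meets this part exactly once. So the part projects homeomorphically onto a convex polygon and is a disk. Gluing on the bits shows that $Q_d$ is a ball.

**The stack is a ball.** Both $\Sigma$ and $\Sigma+M\mathbf 1$ lie in $D$, because their legs in the planes $z=0$ and $z=M$ lie in $F_z$ and its two tubes. Moreover, $\Sigma$ is a disk that contains all six special points.

We build $P$ from the first chamber upwards. A connector consists of the convex sets $\Sigma_d+c_{i-1}c_i$. We add them in order of increasing $i$, and for each $i$ in the cyclic order of the legs. Each new set meets the current union in its base $\Sigma_d+c_{i-1}$, together with at most two parallelograms shared with neighbouring legs. These parallelograms are attached to the base along segments starting at $c_{i-1}$, and if there are two, they share the edge $c_{i-1}c_i$. So the intersection is a disk. The next chamber meets the current union in a copy of $\Sigma$. By gluing, $P$ is a ball.

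**The stacked pieces are balls.** The levels near $0$ and $M$ are $b$-levels. Hence $Q_{b_z}$ contains $\Sigma_{b_z}$ and $\Sigma_{b_z}+M\mathbf 1$, while $Q_{a_z}$ meets $\Sigma_{a_z}$ and $\Sigma_{a_z}+M\mathbf 1$ exactly in their parts with $x\ge N$. Each of these intersections is a convex polygon containing the corresponding special point.

We build $Q^\circ_d$ by adding the copies of $Q_d$ and the sets $\Sigma_d+c_{i-1}c_i$ in order. Each addition meets the current union in one of these polygons or in a copy of $\Sigma_d$. By gluing, $Q^\circ_d$ is a ball. ∎
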